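\documentclass[12pt,a4paper]{amsart}
\usepackage[margin=28mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\ii}{\mathrm i}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\BB}{\mathbb B}
\newcommand{\OO}{\mathcal O}
\newcommand{\bm}{\mathbf m}
\newcommand{\dd}{\partial}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\setlist[enumerate]{label=\textup{(\roman*)},leftmargin=2.2em}

\title[Rationality of stationary axisymmetric black holes]{Rationality of stationary axisymmetric black holes in all dimensions}
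\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $\Phi$ be a coarsely Lipschitz axisymmetric harmonic map into $SL(N,\CC)/SU(N)$, with integral singularities along the axis outside finitely many points. We prove that $\Phi$ and its conformal factor are rational functions of the Weyl coordinates and the distances to these points. Hence stationary vacuum black holes with symmetry $\RR\times U(1)^n$ in dimension $n+3$ are finite soliton solutions, degenerate horizons included, and their moduli spaces are semialgebraic.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Stationary vacuum black holes of dimension $n+3$ with symmetry $\RR\times U(1)^n$ can be constructed in two ways. The inverse scattering method of Belinskii--Zakharov \cite{BZ,Pom} gives closed formulas, starting from a seed solution and finitely many poles. The theory of harmonic maps with prescribed singularities \cite{Wei,KWY,KKRW} gives a solution for all admissible rod data, possibly with conical singularities, but gives no formula. It is natural to ask whether every solution of the second kind is of the first kind. This is a global and finite form of Geroch's conjecture \cite{Ger}, whose local form was proved by Hauser--Ernst \cite{HE}. Without it, the failure of a soliton ansatz says nothing about the non-existence of a black hole, as recently stressed in \cite{Mon}.

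In dimension four, Varzugin \cite{Var} identified the vacuum solutions with non-degenerate horizons as solitons, and Hennig \cite{Hen} proved that the axis potentials of electrovacuum solutions are rational. Lucietti--Tomlinson \cite{LuT} treated asymptotically flat vacuum solutions with non-degenerate horizons in dimensions four and five. They showed that the data on the axis are rational, and derived algebraic equations which the parameters must satisfy. Andersson--Dahl--Nilsson \cite{ADN} recently identified toric gravitational instantons with soliton metrics. Each of these results concerns particular targets and particular asymptotics. To our knowledge the question has remained open in dimension at least six, and for degenerate horizons in dimension five.

We answer it for all targets at once. Let $(\rho,z)$ be the Weyl coordinates, fix points $z_1<\dots<z_\ell$ of the axis, and put $r_j=(\rho^2+(z-z_j)^2)^{1/2}$. An axisymmetric harmonic map $\Phi$ into the positive Hermitian matrices of determinant one is \emph{tame} (Definition~\ref{def:tame}) if it has the following two properties. Near each other point of the axis, it is at bounded distance from $\diag(\rho^{2m_1},\dots,\rho^{2m_N})$ in some basis, with integers $m_\alpha$. It is also coarsely Lipschitz for the hyperbolic metric of the half-plane. Both are $L^\infty$ conditions. No smoothness at the axis and no expansion at infinity is assumed.

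\begin{theorem}[Theorems \ref{thm:rational}, \ref{thm:tau}, \ref{thm:dressing}]\label{main1}
Let $\Phi$ be a tame harmonic map, with dual potential $\Omega$ and conformal factor $\nu$.
\begin{enumerate}
\item The entries of $\Phi$ and $\Omega$, and the function $e^{2\nu}$, are rational functions of $z,\rho^2,r_1,\dots,r_\ell$. They are computed from one finite linear system, whose determinant is $e^{2\nu}$ times a constant and a power of $r_1\cdots r_\ell$.
\item $\Phi$ is a finite soliton solution: it is obtained from a diagonal Weyl solution by a dressing matrix which is rational in the spectral parameter. Multiple poles are allowed.
\end{enumerate}
\end{theorem}

For black holes the size of the linear system depends only on $n$ and $\ell$. This leads to the second result.

\begin{theorem}[Theorems \ref{thm:bh}, \ref{thm:moduli}]\label{main2}
Consider stationary vacuum solutions with symmetry $\RR\times U(1)^n$, $n\ge1$, with a flat or Kaluza--Klein end and finitely many horizons, degenerate or not (Definition~\ref{def:bh}).
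\begin{enumerate}
\item All coefficients of the spacetime metric are rational functions of $z,\rho^2,r_1,\dots,r_\ell$.
\item The monodromy matrix is rational. Its finite poles lie among the $z_j$. They are at most double at degenerate horizons and at most simple otherwise.
\item For each rod structure, the moduli space of solutions without conical singularities is semialgebraic. It has finitely many components, and there is an algorithm deciding whether it is empty.
\end{enumerate}
\end{theorem}

The starting point of the proof is the method of Li--Tian \cite[\S5.1]{LT}. They obtain regularity of a Hermitian--Einstein metric along a divisor from a weak comparison with a model metric, by taking logarithmic difference quotients and cutting off near the divisor. By an observation of Witten \cite{Wit} and Ward \cite{Ward}, an axisymmetric harmonic map is a Hermitian--Einstein metric on a domain of $\CC^2$, and the axis becomes a divisor. Since the weights are integers, difference quotients can be taken in every direction. This shows that the current has a triangular residue on the axis, which is what allows the wave function to be continued across the real spectral line.

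The remaining singularities of the wave function are isolated. To exclude essential singularities, we estimate parallel transport along hyperbolic geodesics. This step replaces the asymptotic expansions used in earlier work, and treats corners, degenerate horizons and infinity in the same way.

Several ingredients are classical. The linear system and the monodromy matrix go back to \cite{BZ,BM}, and integration along the axis is used in \cite{Var,Hen,LuT}. The conformal factor was identified with a tau function by Korotkin--Nicolai \cite{KN}. The lift in Lemma~\ref{lem:junction} is the Hopf lift of Kronheimer \cite{Kro}. For axis regularity with hyperbolic target, see \cite{LT92,Wei,HKWX,LS}.

Section~\ref{sec:pre} fixes notation and recalls the linear system. Section~\ref{sec:HE} contains the regularity theory. In Section~\ref{sec:wave} we prove that the wave function is rational in the spectral parameter. In Section~\ref{sec:rec} we reconstruct $\Phi$ and $\nu$ from it. Section~\ref{sec:bh} gives the application to black holes.

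\medskip
\noindent\textbf{Declaration of AI use.} This paper was written by an AI system.

\section{Preliminaries}\label{sec:pre}

The following notation is fixed.
\begin{itemize}[leftmargin=2.2em]
\item $\HH=\{\xi=z+\ii\rho:\rho>0\}$, with hyperbolic metric $|d\xi|^2/\rho^2$ and distance $d_\HH$. Its boundary line is the \textbf{axis}.
\item $S=\{z_1<\dots<z_\ell\}\subset\RR$ is the set of \textbf{junctions}. The components $I_0,\dots,I_\ell$ of $\RR\setminus S$, in increasing order, are the \textbf{rods}. We put $r_j=|\xi-z_j|$.
\item $\mathcal P_N$ is the space of positive Hermitian $N\times N$ matrices, with distance $\dist(\Phi,\Phi')^2=\tr(\log\Phi^{-1}\Phi')^2$. We write $\Phi\asymp\Phi'$ if $C^{-1}\Phi'\le\Phi\le C\Phi'$ for a constant $C$.
\item A \textbf{change of basis} is $\Phi\mapsto g^*\Phi g$ with $g$ constant and invertible.
\end{itemize}

\subsection{Tame harmonic maps}
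For a smooth map $\Phi:\HH\to\mathcal P_N$ put $J=\Phi^{-1}d\Phi$ and $|d\Phi|^2=\tr(J_\rho^2+J_z^2)$. The matrices $J_\rho,J_z$ are self-adjoint with respect to $\Phi$. We call $\Phi$ \textbf{harmonic} if
\begin{equation}\label{eq:harm}
\dd_\rho(\rho J_\rho)+\dd_z(\rho J_z)=0.
\end{equation}
Equivalently, $K:=\rho(J_\rho\,dz-J_z\,d\rho)$ is closed. The \textbf{dual potential} $\Omega$ and the real \textbf{conformal factor} $\nu$ are defined up to constants by
\begin{equation}\label{eq:nu}
d\Omega=K,\qquad \dd_\xi\nu=\frac{\ii\rho}{4}\tr J_\xi^2,\qquad\text{where } J_\xi=\tfrac12(J_z-\ii J_\rho).
\end{equation}

\begin{definition}\label{def:tame}
A harmonic map $\Phi$ with $\det\Phi=1$ is \textbf{tame} if the following hold.
\begin{enumerate}
\item Near every point of every rod, after a change of basis, $\Phi\asymp\rho^{2\bm}$ for some $\bm=\diag(m_1,\dots,m_N)$ with integer entries.
\item There is a constant $C$ such that $\dist(\Phi(\xi),\Phi(\xi'))\le C$ whenever $d_\HH(\xi,\xi')\le1$.
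\end{enumerate}
\end{definition}

\begin{remark}
Neither condition can be dropped from Theorem~\ref{main1}. For irrational $c$, the map $\diag(\rho^{2c},\rho^{-2c})$ satisfies (ii). The Curzon map $\diag(e^{1/r_1},e^{-1/r_1})$ satisfies (i). Neither is algebraic.

The condition $\det\Phi=1$ is harmless, since $\Phi$ can be replaced by $\Phi\oplus(\det\Phi)^{-1}$. Every symmetric space of noncompact type embeds totally geodesically in some $\mathcal P_N$, and a coroot has integer eigenvalues in every finite-dimensional representation. So the definition also covers coset models, such as Einstein--Maxwell theory, whose axis singularities point along a coroot.
\end{remark}

\subsection{The linear system}
On $\HH\times\CC^*$, with second coordinate $\lambda$, put
\[
k=z+\frac12\Big(\lambda-\frac{\rho^2}{\lambda}\Big),\qquad
R=\frac12\Big(\lambda+\frac{\rho^2}{\lambda}\Big),\qquad
\gamma=\frac{\lambda+\ii\rho}{\lambda-\ii\rho}.
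\]
Then
\begin{equation}\label{eq:ids}
k-\xi=\frac{(\lambda-\ii\rho)^2}{2\lambda},\quad
k-\bar\xi=\frac{(\lambda+\ii\rho)^2}{2\lambda},\quad
R^2=(k-\xi)(k-\bar\xi),\quad \gamma=\frac R{k-\xi}.
\end{equation}
For fixed $\xi$, the map $\lambda\mapsto k$ is a double cover of the sphere, branched at $\lambda=\pm\ii\rho$. Over $k=\infty$ lie $\lambda=0$ and $\lambda=\infty$. Over a real number $c$ lie $\mu_c^\pm=c-z\pm|\xi-c|$, and we write $\mu_j^\pm$ when $c=z_j$.

From now on, differentials on $\HH\times\CC^*$ are taken along the level sets $Z_k$ of $k$. For example,
\begin{equation}\label{eq:dlambda}
d\log\lambda=-\frac{d\xi}{\lambda-\ii\rho}-\frac{d\bar\xi}{\lambda+\ii\rho}.
\end{equation}
The linear system of $\Phi$ is $d\Psi=\Theta\Psi$, where
\begin{equation}\label{eq:theta}
\Theta=\frac{\ii\rho J_\xi\,d\xi}{\lambda-\ii\rho}-\frac{\ii\rho J_{\bar\xi}\,d\bar\xi}{\lambda+\ii\rho}
=\frac{\lambda K-\rho^2J}{\lambda^2+\rho^2}=\frac12(X-J),\qquad
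X:=\gamma J_\xi\,d\xi+\gamma^{-1}J_{\bar\xi}\,d\bar\xi .
\end{equation}

\begin{lemma}\label{lem:flat}
Let $\Phi$ be harmonic and $k\notin\RR$.
\begin{enumerate}
\item $\lambda$ maps $Z_k$ diffeomorphically onto the open strip between $\RR$ and $\RR+2\ii\im k$. The projection $Z_k\to\HH$ is a double cover, branched at the point $k^+\in\{k,\bar k\}$ that lies in $\HH$.
\item $d-\Theta$ is a smooth flat connection on $Z_k$, depending smoothly on $k$.
\item A nonzero solution of $d\psi=\Theta\psi$ satisfies
\begin{equation}\label{eq:norm}
d\log|\psi|_\Phi=\frac{\re\langle X\psi,\psi\rangle_\Phi}{2|\psi|_\Phi^2}.
\end{equation}
Where $d_\HH(\xi,k^+)\ge1$, the right side has hyperbolic length at most $\rho|d\Phi|$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $2\im k=(1+\rho^2/|\lambda|^2)\im\lambda$. This determines $\rho$, and then $z$, from $(k,\lambda)$. Together with \eqref{eq:ids} it proves (i).

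By \eqref{eq:ids}, the forms $d\xi/(\lambda-\ii\rho)$ and $d\bar\xi/(\lambda+\ii\rho)$ are smooth on $Z_k$, hence so is $\Theta$. Flatness need only be checked away from the branch point. Put $\gamma_\pm=(\gamma^{\pm1}-1)/2$, so that $\Theta=\gamma_+J_\xi d\xi+\gamma_-J_{\bar\xi}d\bar\xi$. From $\gamma^2=(k-\bar\xi)/(k-\xi)$ we get
\[
\gamma_++\gamma_-+2\gamma_+\gamma_-=0,\qquad
\dd_{\bar\xi}\gamma_+=\dd_\xi\gamma_-=\frac{\gamma_--\gamma_+}{4\ii\rho}.
\]
The Maurer--Cartan equation and \eqref{eq:harm} read
\[
\dd_\xi J_{\bar\xi}-\dd_{\bar\xi}J_\xi=-[J_\xi,J_{\bar\xi}],\qquad
\dd_\xi J_{\bar\xi}+\dd_{\bar\xi}J_\xi=\frac{J_\xi-J_{\bar\xi}}{2\ii\rho}.
\]
Substituting gives $d\Theta=\Theta\wedge\Theta$.

Formula \eqref{eq:norm} follows from $d\Phi=\Phi J$ and $\Theta=\frac12(X-J)$. The larger of $|\gamma|^{\pm2}$ equals $\coth(d_\HH(\xi,k^+)/2)$, which is less than $4$ in the stated region. The $\Phi$-norms of $J_\xi$ and $J_{\bar\xi}$ are $|d\Phi|/2$. This gives the bound.
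\end{proof}

\section{From harmonic maps to Hermitian--Einstein metrics}\label{sec:HE}

Let $(p_1,p_2)=(p,q)$ be coordinates on $\CC^2$ and let $D=\{pq=0\}$. Subscripts $j,\bar j$ denote derivatives. The Hermitian--Einstein equation for a map $u$ into $\mathcal P_N$ is
\begin{equation}\label{eq:HE}
\sum_{j=1}^2\dd_{\bar j}(u^{-1}u_j)=0.
\end{equation}
It is preserved by $u\mapsto h^*uh$ when $h$ is holomorphic and invertible.

\subsection{Regularity from boundedness}
Results of the following type appear in \cite{BS}, and the subharmonicity in the proof is a variant of that in \cite{Don}. We give a direct proof by the logarithmic difference quotient of \cite[\S5.1]{LT}.

\begin{proposition}\label{prop:removable}
Let $\BB'\Subset\BB$ be balls in $\CC^2$. Let $u$ be a smooth solution of \eqref{eq:HE} on $\BB\setminus D$ with $C_0^{-1}\le u\le C_0$. Then $u$ extends smoothly to $\BB$. Its derivatives on $\BB'$ are bounded in terms of their order, $N$, $C_0$ and the two balls.
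\end{proposition}

\begin{proof}
The equation can be written as
\begin{equation}\label{eq:HE2}
\sum_ju_{j\bar j}=\sum_j(u_j)^*u^{-1}u_j.
\end{equation}
Thus $\Delta\tr u\ge c|du|^2$ with $c>0$. Let $\eta_\varepsilon$ be a product of logarithmic cutoffs in $|p|$ and $|q|$. It vanishes near $D$, tends to $1$ off $D$, and satisfies $\|d\eta_\varepsilon\|_{L^2(\BB)}\to0$. For $\eta\in C_c^\infty(\BB)$, multiplication by $\eta^2\eta_\varepsilon^2$ and Cauchy--Schwarz give
\[
\int\eta^2\eta_\varepsilon^2|du|^2\le C\int|d(\eta\eta_\varepsilon)|^2.
\]
Hence $du$ is bounded in $L^2_{\rm loc}(\BB)$. The same cutoffs show that $u\in W^{1,2}_{\rm loc}(\BB)$ and that \eqref{eq:HE2} holds weakly across $D$.

Let $Y$ be a unit vector and $h$ a small real number. Away from $D_h=D\cup(D-hY)$ put
\[
u_h=u(\cdot+hY),\qquad s=\log(u^{-1}u_h),\qquad u^\theta=ue^{\theta s}\quad(0\le\theta\le1).
\]
Each $u^\theta$ is positive Hermitian and $s^*u^\theta=u^\theta s$. With $A_j^\theta=(u^\theta)^{-1}\dd_ju^\theta$, we have
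\[
\dd_\theta A^\theta_j=s_j+[A_j^\theta,s]=(u^\theta)^{-1}(s_{\bar j})^*u^\theta .
\]
The second equality comes from differentiating $s^*u^\theta=u^\theta s$. The first equality gives
\[
\tfrac12\dd_j\tr s^2=\tr\big(s(A_j^1-A_j^0)\big).
\]
Both $u$ and $u_h$ solve \eqref{eq:HE}, so $\sum_j\dd_{\bar j}(A^1_j-A^0_j)=0$. Therefore
\[
\frac12\sum_j\dd_{\bar j}\dd_j\tr s^2
=\sum_j\int_0^1\tr\big(s_{\bar j}(u^\theta)^{-1}(s_{\bar j})^*u^\theta\big)\,d\theta\ge0.
\]
The function $\tr s^2$ is bounded and $D_h$ is polar, so it extends subharmonically across $D_h$. It is comparable to $|u_h-u|^2$. For a ball $\BB''$ with $\BB'\Subset\BB''\Subset\BB$, the mean value inequality gives
\[
\sup_{\BB'\setminus D_h}|u_h-u|^2\le C\int_{\BB''}|u_h-u|^2\le Ch^2 .
\]
So $u$ is locally Lipschitz, and the right side of \eqref{eq:HE2} is locally bounded. The $W^{2,r}$ and Schauder estimates for the Laplacian finish the proof.
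\end{proof}

\subsection{The current along a rod}
If $\Phi$ is harmonic, then $H(p,q):=\Phi(\rho=|p|,\,z=\re q)$ solves \eqref{eq:HE}. Indeed,
\[
4\dd_{\bar p}(H^{-1}H_p)=\rho^{-1}\dd_\rho(\rho J_\rho),\qquad 4\dd_{\bar q}(H^{-1}H_q)=\dd_zJ_z.
\]

\begin{lemma}\label{lem:rod}
Suppose $\Phi$ is harmonic and $\Phi\asymp\rho^{2\bm}$ near a point of the axis, with $\bm$ integral. Then $\rho J_\rho$ and $J_z$ extend continuously to the axis near this point. The matrix $Q(z)=\frac12\rho J_\rho|_{\rho=0}$ satisfies
\begin{equation}\label{eq:triangular}
(Q-\bm)_{\alpha\beta}=0\qquad\text{whenever }m_\alpha\le m_\beta .
\end{equation}
\end{lemma}

\begin{proof}
The metric $u=(p^{-\bm})^*Hp^{-\bm}$ is single-valued and solves \eqref{eq:HE}. It is bounded together with its inverse. By Proposition~\ref{prop:removable} it is smooth across $p=0$. Since $\frac12\rho J_\rho=pH^{-1}H_p$, we have
\[
(\tfrac12\rho J_\rho-\bm)_{\alpha\beta}=p^{m_\beta-m_\alpha+1}(u^{-1}u_p)_{\alpha\beta},\qquad
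(J_z)_{\alpha\beta}=p^{m_\beta-m_\alpha}(u^{-1}\dd_zu)_{\alpha\beta}.
\]
Each of these has the form $p^{-l}F$, with $F$ smooth, and is invariant under rotations of $p$. If $l\le0$ it is continuous, and for $l<0$ it vanishes at $p=0$. If $l>0$, invariance forces the Taylor polynomial of $F$ of order $l$ in $(p,\bar p)$ to be a multiple of $p^l$. So $p^{-l}F$ is again continuous.
\end{proof}

\begin{lemma}\label{lem:gradient}
A tame map satisfies $\sup_\HH\rho|d\Phi|<\infty$.
\end{lemma}

\begin{proof}
The isometries $\xi\mapsto c\xi+c'$ of $\HH$, with $c>0$ and $c'\in\RR$, preserve \eqref{eq:harm}. So do changes of basis. We may thus assume that the point in question is $\ii$ and that $\Phi(\ii)=1$. By Definition~\ref{def:tame}(ii), $H^{\pm1}$ is uniformly bounded on the ball of radius $1/4$ about $(1,0)$. Now apply Proposition~\ref{prop:removable}.
\end{proof}

\subsection{The current at a junction}
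The next lemma is needed only for the orders of the poles. We write $\|\cdot\|$ for the spectral radius, which for $J_\rho$ and $J_z$ is the operator norm with respect to $\Phi$.

\begin{lemma}\label{lem:junction}
Write $\xi-z_j=(x+\ii y)^2$ with $x,y>0$. Suppose $\Phi$ is harmonic and $\Phi\asymp x^{2\mathbf a}y^{2\mathbf b}$ near $z_j$, for integral diagonal matrices $\mathbf a,\mathbf b$. Then $\rho\|J_z\|\to\|\mathbf a-\mathbf b\|$ as $\rho\to0$ along $z=z_j$.
\end{lemma}

\begin{proof}
Since $\rho=2xy$, equation \eqref{eq:harm} becomes $x^{-1}\dd_x(xJ_x)+y^{-1}\dd_y(yJ_y)=0$. So $\Phi(x=|p|,y=|q|)$ solves \eqref{eq:HE}. Write it as $(p^{\mathbf a}q^{\mathbf b})^*u\,p^{\mathbf a}q^{\mathbf b}$. By Proposition~\ref{prop:removable}, $u$ is smooth at the origin. The matrix $r_jJ_z=\frac12(xJ_x-yJ_y)$ is conjugate to
\[
\mathbf a-\mathbf b+pu^{-1}u_p-qu^{-1}u_q,
\]
which tends to $\mathbf a-\mathbf b$.
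\end{proof}

\section{Rationality in the spectral parameter}\label{sec:wave}

In this section and the next, $\Phi$ is tame. Fix $z_*\in I_\ell$, and choose the basis so that $\Phi\asymp\rho^{2\bm_*}$ near $z_*$. Note that $\tr\bm_*=0$.

\subsection{The wave function}
Let $k\notin\RR$. One boundary line of the strip $Z_k$ is the copy of the axis on which $\rho=0$ and $\lambda=2(k-z)$. By Lemma~\ref{lem:rod} and \eqref{eq:theta}, $\Theta$ extends continuously to this line away from $S$. A solution of the linear system therefore extends there too, and satisfies
\begin{equation}\label{eq:axis}
\dd_z\Psi=\frac{Q(z)}{k-z}\Psi .
\end{equation}

\begin{definition}
The \textbf{wave function} $\Psi(\xi,\lambda)$ is the solution of $d\Psi=\Theta\Psi$ on each $Z_k$, $k\notin\RR$, whose value at the boundary point $z_*$ is $(k-z_*)^{-\bm_*}$.
\end{definition}

It is well defined because $Z_k$ is simply connected. It has determinant one because $\tr\Theta=0$. Along a fixed path in the half-plane that avoids the branch point, $\Theta$ depends holomorphically on $k$, and so does parallel transport. By this and Lemma~\ref{lem:flat}(ii), $\Psi$ is smooth in $(\xi,\lambda)$ and holomorphic in $\lambda\in\CC\setminus\RR$. The points $\lambda=\pm\ii\rho$ are removable by continuity. All paths below that end on the axis are taken normal to it at their ends.

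\begin{proposition}\label{prop:cross}
For each $\xi$, the function $\Psi(\xi,\cdot)$ extends holomorphically to the complement of the $2\ell+2$ points $0,\infty,\mu_1^\pm,\dots,\mu_\ell^\pm$.
\end{proposition}

\begin{proof}
Let $k_0\in\RR\setminus S$. Choose $c_-<k_0<c_+$ so close to $k_0$ that, in a suitable basis, Lemma~\ref{lem:rod} applies on $[c_-,c_+]$. On this interval write $\Psi=(k-z)^{-\bm}Y$. Then \eqref{eq:axis} becomes
\[
\dd_zY=EY,\qquad E_{\alpha\beta}=(Q-\bm)_{\alpha\beta}(k-z)^{m_\alpha-m_\beta-1}.
\]
By \eqref{eq:triangular}, $E$ is polynomial in $k$. So the transport along the axis from $c_+$ to $c_-$ is holomorphic and invertible for $k$ near $k_0$. It is given by one formula for both signs of $\im k$.

We claim that the values of $\Psi$ at the boundary points $c_\pm$ extend holomorphically to $k=k_0$. If $k_0=z_*$, then $Y=1$ at $z_*$, and the claim follows from the equation for $Y$. Otherwise let $c\in\{c_-,c_+\}$ lie on the same side of $k_0$ as $z_*$, and join $z_*$ to $c$ by an arc through $\HH$. For $k=k_0$, the branch $\lambda=\mu_{k_0}^{\pm}$ with the sign of $k_0-z_*$ is real and nonzero along the closed arc. It equals $2(k_0-z)$ at both ends. Hence transport along the arc is holomorphic for $k$ near $k_0$. This proves the claim at $c$, and the preceding paragraph proves it at the other endpoint.

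Finally, transport from $c_-$ and from $c_+$ to $\xi$ along fixed arcs. For the same reason these transports are holomorphic near $k_0$. The first arrives near $\mu_{k_0}^+$, and the second near $\mu_{k_0}^-$.
\end{proof}

\subsection{Growth at the remaining points}

\begin{lemma}\label{lem:pole}
Let $F$ be holomorphic on a punctured disc about $w=0$. If $|F(w)|\le C|\im w|^{-l}$ for an integer $l\geq0$, then $F$ is meromorphic at $0$.
\end{lemma}

\begin{proof}
On the circle $|w|=r$ we have $|w^2-r^2|=2r|\im w|$. So the function
\[
F(w)(w^2-\varepsilon^2/4)^l(w^2-4\varepsilon^2)^l
\]
is $O(\varepsilon^{3l})$ on the circles $|w|=\varepsilon/2$ and $|w|=2\varepsilon$. The maximum principle gives $F=O(\varepsilon^{-l})$ on $|w|=\varepsilon$.
\end{proof}

\begin{theorem}\label{thm:wave}
For each $\xi$, the function $\Psi(\xi,\cdot)$ is rational, with poles only among $0,\infty,\mu_j^+$.
\end{theorem}

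\begin{proof}
Let $s\in S\cup\{\infty\}$. Put $w=k-s$ if $s$ is finite and $w=1/k$ otherwise. This is a local coordinate at each of the two points over $s$.

Transport from $z_*$ to $\xi$ along a fixed arc is holomorphic and invertible near $w=0$. It arrives near $\mu_j^-$ if $s=z_j$, and near $\lambda=\infty$ if $s=\infty$. At this first point, $\Psi$ is therefore an invertible holomorphic matrix times $(k-z_*)^{-\bm_*}$.

To reach the second point for non-real $k$, we use the following loop. Start at $\xi$ and follow the hyperbolic geodesic toward $k^+$ until the distance to $k^+$ is $1$. Go once around the circle of radius $1$ about $k^+$, and return along the geodesic. This loop changes the sheet of $Z_k$. Its hyperbolic length is at most
\[
2d_\HH(\xi,k^+)+2\pi\sinh1\le2\log\frac1{|\im w|}+C(\xi).
\]
Put $L=\sup\rho|d\Phi|$, which is finite by Lemma~\ref{lem:gradient}. By Lemma~\ref{lem:flat}(iii), the transport along the loop has norm at most $C|\im w|^{-2L}$. Proposition~\ref{prop:cross} and Lemma~\ref{lem:pole} show that $\Psi$ is meromorphic at the second point as well.
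\end{proof}

Let $\sigma$ run over the $2\ell+2$ labels $0,\infty,\mu_j^\pm$, each with its local coordinate $w$. Fix $\xi_0\in\HH$, and let $C_\sigma(w)$ be the meromorphic germ of $\Psi(\xi_0,\cdot)$ at $\sigma$. Transport from $\xi_0$ to $\xi$ along a fixed path gives
\begin{equation}\label{eq:local}
\Psi(\xi,\cdot)=U_\sigma(\xi,w)\,C_\sigma(w)\quad\text{near }\sigma,
\end{equation}
where $U_\sigma$ is holomorphic and invertible at $w=0$. By \eqref{eq:theta}, $\Theta=-J$ at $\lambda=0$, and $\Theta=\frac w2K+O(w^2)$ near $\lambda=\infty$. Hence
\begin{equation}\label{eq:U}
U_0(\xi,0)=\Phi(\xi)^{-1}\Phi(\xi_0),\qquad
U_\infty(\xi,w)=1+\tfrac w2\big(\Omega(\xi)-\Omega(\xi_0)\big)+O(w^2).
\end{equation}
By \eqref{eq:local}, the orders of the poles do not depend on $\xi$.

\begin{proposition}\label{prop:order}
The poles of $\Psi$ and $\Psi^{-1}$ at $\mu_j^+$ have order at most
\[
\limsup_{\rho\to0}\rho\|J_z(z_j+\ii\rho)\|.
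\]
Their poles at $0$ and $\infty$ have order at most $\|\bm_*\|+\limsup_{\rho\to\infty}\rho\|J_\rho(\ii\rho)\|$.
\end{proposition}

\begin{proof}
Take $k=c+\ii\varepsilon$ and let $\xi$ move on the line $z=c$. There $\gamma^2=(\varepsilon+\rho)/(\varepsilon-\rho)$. The self-adjoint part of $X(\dd_\rho)$ is
\[
\pm\frac{\rho J_z}{\sqrt{\rho^2-\varepsilon^2}}\quad(\rho>\varepsilon),\qquad
\pm\frac{\varepsilon J_\rho}{\sqrt{\varepsilon^2-\rho^2}}\quad(\rho<\varepsilon).
\]
Use the loop in the proof of Theorem~\ref{thm:wave}, based on this line. Take $c=z_j$ and $\varepsilon\to0$ in the first case, and $c=0$ and $\varepsilon\to\infty$ in the second. Let $L'$ be any number larger than the relevant upper limit. By \eqref{eq:norm}, each of the two straight legs changes $\log|\psi|_\Phi$ by at most $\frac12L'|\log\varepsilon|+C$ in absolute value. The circle changes it by a bounded amount. So the transport along the loop and its inverse are $O(|w|^{-L'})$ for these values of $w$. This bounds the orders of the poles. The term $\|\bm_*\|$ comes from the normalization of $\Psi$.
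\end{proof}

\section{Reconstruction of the harmonic map}\label{sec:rec}

Fix an integer $\kappa\ge1$ bounding the orders of all poles of $\Psi^{\pm1}$. Let $\mathcal R$ be the ring of functions $\CC[z,\rho^2,r_1^{\pm1},\dots,r_\ell^{\pm1}]$ on $\HH$.

\subsection{A finite linear system}
Let $\OO=\CC\{w\}$, and regard elements of $\OO^N$ as row vectors. Put
\[
\Lambda_\sigma=\OO^NC_\sigma\quad(\sigma\ne\infty),\qquad \Lambda_\infty=w\OO^NC_\infty,\qquad
V=\bigoplus_\sigma w^{-\kappa}\OO^N/\Lambda_\sigma .
\]
We have $w^{\kappa+1}\OO^N\subset\Lambda_\sigma\subset w^{-\kappa}\OO^N$. Since $\det C_\sigma=1$,
\begin{equation}\label{eq:dim}
\dim V=N\big(2\kappa(\ell+1)+1\big).
\end{equation}

Let $W$ be the space of pairs $(A,B)$ of rational row vectors in $k$ of the following kind. Their finite poles lie in $S$ and have order at most $\kappa$. At infinity, $A=O(k^\kappa)$ and $B=O(k^{\kappa-1})$. Then $\dim W=\dim V$.

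For each $\xi$, the map $(A,B)\mapsto A+RB$ identifies $W$ with the rational row vectors in $\lambda$ that have poles only at the points $\sigma$, of order at most $\kappa$. To see this, take even and odd parts under the deck transformation $\lambda\mapsto-\rho^2/\lambda$, which sends $R$ to $-R$. Expanding at the points $\sigma$ defines a linear map
\[
T_\xi:W\longrightarrow V,\qquad T_\xi(A,B)=[A+RB].
\]
The spaces $V$ and $W$ do not depend on $\xi$. Fix bases in them and put $\tau(\xi)=\det T_\xi$. The expansions of $R$ are
\[
\pm r_j\Big(1+\frac{2(z_j-z)w+w^2}{r_j^2}\Big)^{1/2}\ \text{ at }\mu_j^\pm,\qquad
\pm\frac{\big(1-2zw+(z^2+\rho^2)w^2\big)^{1/2}}{w}\ \text{ at }\infty,0 .
\]
So the entries of $T_\xi$ lie in $\mathcal R$. They involve only the terms of these series of order at most $2\kappa$.

\begin{lemma}\label{lem:iso}
$T_\xi$ is an isomorphism for every $\xi\in\HH$.
\end{lemma}

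\begin{proof}
Suppose $\psi=A+RB$ lies in every $\Lambda_\sigma$. By \eqref{eq:local}, $\psi\Psi^{-1}$ is holomorphic on the whole sphere and vanishes at $\lambda=\infty$. Hence $\psi=0$. Since $\dim W=\dim V$, the lemma follows.
\end{proof}

\begin{theorem}\label{thm:rational}
The function $\tau\in\mathcal R$ has no zeros on $\HH$. The entries of $\tau\Phi^{-1}$ and $\tau\Omega$ lie in $\mathcal R$. All their degrees are bounded by a computable function of $N,\ell,\kappa$.
\end{theorem}

\begin{proof}
Consider the $\alpha$-th row of $\Psi(\xi,\cdot)$. By \eqref{eq:local} it lies in $\Lambda_\sigma$ for $\sigma\ne\infty$. By \eqref{eq:U} it is congruent to the $\alpha$-th row of $C_\infty$ modulo $\Lambda_\infty$. So it is the image under $T_\xi^{-1}$ of a vector of $V$ that does not depend on $\xi$. By Cramer's rule, $\tau\Psi=A+RB$ for matrices $A,B$ whose coefficients lie in $\mathcal R$.

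It follows that the Taylor coefficients of $\tau U_\sigma=\tau\Psi C_\sigma^{-1}$ lie in $\mathcal R$. Now apply \eqref{eq:U}. The size of the determinants is \eqref{eq:dim}, and only terms of $R$ of order at most $2\kappa+1$ are used. This gives the degree bound.
\end{proof}

\subsection{The conformal factor}

\begin{theorem}\label{thm:tau}
There is a nonzero constant $c$ such that
\[
e^{2\nu}=c\,\tau\,(r_1\cdots r_\ell)^{-N\kappa}.
\]
\end{theorem}

\begin{proof}
We compute $\dd_\xi\log\tau=\tr(T^{-1}\dd_\xi T)$. At fixed $k$, \eqref{eq:ids} gives $\dd_\xi R=-\gamma/2$. For $(A,B)\in W$ put $B'(k)=(B(k)-B(\xi))/(k-\xi)$. Then $(0,B')\in W$ and $\gamma B=RB'+\gamma B(\xi)$. Hence
\begin{equation}\label{eq:dT}
T^{-1}\dd_\xi T(A,B)=-\tfrac12(0,B')-\tfrac12T^{-1}[\gamma B(\xi)].
\end{equation}

The operator $B\mapsto B'$ is triangular in the basis of partial fractions. Its diagonal entry is $0$ on $k^l$, and $-1/(\xi-z_j)$ on $(k-z_j)^{-l}$ for $1\le l\le\kappa$. So the first term in \eqref{eq:dT} has trace
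\[
\frac{N\kappa}2\sum_j\frac1{\xi-z_j}=N\kappa\sum_j\dd_\xi\log r_j.
\]

For the second term, let $b$ be a constant row vector and put
\[
\psi_b(\lambda)=b-2\ii\rho\,b\,\frac{\Psi(\ii\rho)^{-1}\Psi(\lambda)-1}{\lambda-\ii\rho},
\]
where the argument $\xi$ of $\Psi$ is suppressed. This is regular at $\lambda=\ii\rho$, so $\psi_b=A_b+RB_b$ with $(A_b,B_b)\in W$. Moreover,
\[
\gamma b-\psi_b=\frac{2\ii\rho}{\lambda-\ii\rho}\,b\,\Psi(\ii\rho)^{-1}\Psi(\lambda)
\]
lies in every $\Lambda_\sigma$, including $\Lambda_\infty$. Thus $T^{-1}[\gamma b]=(A_b,B_b)$. At $\lambda=\ii\rho$ we have $k=\xi$, $\dd_\lambda k=0$, $R=0$ and $\dd_\lambda R=1$. Therefore
\[
B_b(\xi)=\dd_\lambda\psi_b(\ii\rho)=-\ii\rho\,b\,(\Psi^{-1}\Psi_{\lambda\lambda})(\ii\rho).
\]
The second term in \eqref{eq:dT} factors through $b=B(\xi)$. Its trace is therefore $-\frac12$ times the trace of $b\mapsto B_b(\xi)$, that is,
\[
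\frac{\ii\rho}2\tr(\Psi^{-1}\Psi_{\lambda\lambda})(\ii\rho)=\frac{\ii\rho}2\tr(\Psi_\lambda\Psi^{-1})^2(\ii\rho).
\]
The equality follows by differentiating $\tr(\Psi^{-1}\Psi_\lambda)=0$.

By \eqref{eq:dlambda}, the $d\xi$ component of the linear system is
\[
\Psi_\xi-\frac{\lambda}{\lambda-\ii\rho}\Psi_\lambda=\frac{\ii\rho}{\lambda-\ii\rho}J_\xi\Psi ,
\]
with $\Psi_\xi$ taken at fixed $\lambda$. Its residue at $\lambda=\ii\rho$ gives $(\Psi_\lambda\Psi^{-1})(\ii\rho)=-J_\xi$. By \eqref{eq:nu}, we conclude that
\[
\dd_\xi\log\tau=\dd_\xi\Big(2\nu+N\kappa\sum_j\log r_j\Big).
\]
The same computation at $\lambda=-\ii\rho$ gives this identity with $\dd_{\bar\xi}$ in place of $\dd_\xi$.
\end{proof}

\subsection{The monodromy matrix and the seed}
For a matrix function of $\lambda$ put $F^\dagger(\lambda)=F(-\rho^2/\bar\lambda)^*$. For a function of $k$ alone this means $F^\dagger(k)=F(\bar k)^*$. The involution $\lambda\mapsto-\rho^2/\bar\lambda$ sends $\gamma$ to $-1/\bar\gamma$, so \eqref{eq:theta} gives $\Theta^\dagger\Phi+d\Phi+\Phi\Theta=0$. Hence the \textbf{monodromy matrix}
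\[
M:=\Psi^\dagger\Phi\Psi
\]
is constant on each $Z_k$ with $k\notin\RR$. By Theorem~\ref{thm:wave} it is a rational function of $k$, with finite poles only in $S$. It satisfies $M^\dagger=M$.

A \textbf{Weyl solution} will mean a diagonal map whose entries are finite products of integer powers of the functions $|\xi-c|\pm(z-c)$, with $c\in\RR$. Using \eqref{eq:dlambda}, one checks that $\phi=|\xi-c|\pm(z-c)$ has the scalar wave function $\psi=1-\mu_c^\pm/\lambda$, and that
\begin{equation}\label{eq:scalar}
\psi^\dagger\phi\,\psi=\pm2(k-c).
\end{equation}
Products of these give a diagonal wave function $\Psi_0$ for any Weyl solution $\Phi_0$, with $\Psi_0=1$ at $\lambda=\infty$.

\begin{theorem}\label{thm:dressing}
After a change of basis, there are a Weyl solution $\Phi_0$ and a matrix $\chi(\xi,\lambda)$, rational in $\lambda$, such that $\chi\Psi_0$ solves the linear system of $\Phi$ and
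\[
\chi^\dagger\Phi\chi=\Phi_0,\qquad \chi|_{\lambda=\infty}=1,\qquad \Phi=\Phi_0\,\chi|_{\lambda=0}^{-1}.
\]
The poles of $\chi^{\pm1}$ lie over a finite set of values $k\in\CC$ that does not depend on $\xi$.
\end{theorem}

\begin{proof}
Truncating the Laurent series of $C_\infty$ gives $g\in GL_N(\CC(k))$ such that $C_\infty g^{-1}$ is holomorphic and invertible at $k=\infty$. We may still multiply $g$ on the left by any rational matrix that is holomorphic and invertible at $\infty$.

We use this freedom to make $(g^\dagger)^{-1}Mg^{-1}$ diagonal. After multiplication by a power of $k$, this Hermitian form is finite and nonzero at $\infty$. So its value there has a non-null vector. Take that as the first basis vector, orthogonalize the others against it, and continue by induction. The resulting diagonal entries $f_\alpha$ lie in $\RR(k)$.

Next rescale the basis vectors by constants and by powers of $(k-c)/k$ with $c\notin\RR$. This removes the non-real zeros and poles of $f_\alpha$, and makes it a product of integer powers of functions $\pm2(k-c)$ with $c\in\RR$. By \eqref{eq:scalar}, there is a Weyl solution with $\Psi_0^\dagger\Phi_0\Psi_0=\diag(f_\alpha)$.

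Put $\chi=\Psi g^{-1}\Psi_0^{-1}$. Then $\chi\Psi_0$ solves the linear system and $\chi^\dagger\Phi\chi=\Phi_0$. By \eqref{eq:local} and \eqref{eq:U}, the value of $\chi$ at $\lambda=\infty$ is a constant invertible matrix. A change of basis makes it $1$. Evaluating $\chi^\dagger\Phi\chi=\Phi_0$ at $\lambda=0$ gives the formula for $\Phi$. The finite poles come from those of $\Psi^{\pm1}$, $g^{\pm1}$ and $\Psi_0^{\pm1}$.
\end{proof}

This completes the proof of Theorem~\ref{main1}.

\section{Moduli of stationary black holes}\label{sec:bh}

\subsection{Rod data and solutions}
Let $n\ge1$ and $N=n+1$. Consider a metric in Weyl--Papapetrou form
\begin{equation}\label{eq:metric}
f^{-1}e^{2\nu}(d\rho^2+dz^2)-f^{-1}\rho^2dt^2+G_{ab}(d\phi^a+v^adt)(d\phi^b+v^bdt),\qquad f=\det G,
\end{equation}
where $1\le a,b\le n$. Let $\omega\in\RR^n$ be the twist potential. The \textbf{Maison matrix} $\Phi=\Phi[G,\omega]$ is the matrix of the quadratic form
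\[
f^{-1}(s-\omega\cdot\phi)^2+G(\phi,\phi),\qquad (s,\phi)\in\RR\oplus\RR^n.
\]
We use the standard reduction of the vacuum equations \cite{Mai}, \cite[\S2]{KKRW}. They hold if and only if $\Phi$ is harmonic, $\nu$ is its conformal factor, and $dv^a$ is a fixed nonzero multiple of the entry $K_{a0}$.

A \textbf{rod structure} $\mathfrak R$ labels each rod either as a horizon rod, or as an axis rod with a primitive vector $\mathbf v_j\in\mathbb Z^n$. The rods $I_0$ and $I_\ell$ are axis rods. It also labels each junction as a corner, a horizon endpoint, or a degenerate horizon. The \textbf{parameters} are the junctions $z_j$, a twist constant $\mathbf c_j\in\RR^n$ for each axis rod, and a matrix $h\in GL_n(\RR)$ describing the end.

\begin{definition}\label{def:bh}
A \textbf{solution} with these data is a vacuum metric \eqref{eq:metric} satisfying the following conditions.
\begin{enumerate}
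\item Locally along a horizon rod, $\Phi\asymp1$. Locally along an axis rod $I_j$,
\[
\Phi\asymp\rho^{-2}(s-\mathbf c_j\cdot\phi)^2+\rho^2|\phi|^2+|\phi\wedge\mathbf v_j|^2.
\]
\item Near a junction, in some basis and up to exchanging $x$ and $y$, we have $\Phi\asymp x^{2\mathbf a}y^{2\mathbf b}$ with $\mathbf a=\diag(-1,1,0,\dots,0)$. Here $\mathbf b=\diag(-1,0,1,0,\dots,0)$ at a corner, $\mathbf b=0$ at a horizon endpoint, and $\mathbf b=-\mathbf a$ at a degenerate horizon.
\item As $r=|\xi|\to\infty$, we have $\dist(\Phi,\Phi[G_\infty,\omega_\infty])\to0$. Here $G_\infty=h^TG_0h$, where $G_0$ is $\diag(\rho^2,1,\dots,1)$ or $\diag(r+z,r-z,1,\dots,1)$. Also $\omega_\infty=\mathbf c_0+\eta(z/r)(\mathbf c_\ell-\mathbf c_0)$, where $\eta$ increases linearly from $0$ to $1$ on $[-\frac12,\frac12]$ and is constant on either side.
\end{enumerate}
The solution is \textbf{balanced}, that is, free of conical singularities, if on every axis rod
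\[
\lim_{\rho\to0}\rho^{-2}e^{-2\nu}f\,G(\mathbf v_j,\mathbf v_j)=1.
\]
\end{definition}

For non-degenerate horizons these are the usual boundary conditions of the harmonic map problem, as in \cite{KWY,KKRW}. The model at a degenerate horizon is that of a near-horizon geometry. Indeed, a dilation-invariant solution of \eqref{eq:harm} is a geodesic parametrized by $\log(x/y)$.

\begin{theorem}\label{thm:bh}
The Maison matrix of a solution is tame, and one can take $\kappa=3$ in Section~\ref{sec:rec}. All coefficients of \eqref{eq:metric} are rational functions of $z,\rho^2,r_1,\dots,r_\ell$, computed from a linear system of size $(n+1)(6\ell+7)$. The poles of $M$ are at most simple at corners and horizon endpoints, and at most double at degenerate horizons.
\end{theorem}

\begin{proof}
Condition (i) gives Definition~\ref{def:tame}(i), with weights $0$ or $(-1,1,0,\dots,0)$. The diagonal models at rods and junctions are Lipschitz for the hyperbolic metric. So is the model in (iii) outside a bounded set, by the identity
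\[
|d\Phi|^2=|d\log f|^2+|dG|^2+2f^{-1}G^{ab}\langle d\omega_a,d\omega_b\rangle .
\]
Here $|dG|$ is the norm in $\mathcal P_n$, and the last term is supported where $|z|\le r/2$. Since $\HH\cup\RR\cup\{\infty\}$ is compact, Definition~\ref{def:tame}(ii) follows.

By Lemma~\ref{lem:junction} and Proposition~\ref{prop:order}, the pole of $\Psi^{\pm1}$ at $\mu_j^+$ has order at most $\|\mathbf a-\mathbf b\|$. This equals $2$ at a degenerate horizon and $1$ otherwise. Since $\Psi$ is regular at $\mu_j^-=-\rho^2/\mu_j^+$, the same bound holds for $M=\Psi^\dagger\Phi\Psi$.

In the sector $|z|\le\rho$, the distance from $\Phi$ to $\Phi[G_\infty,0]$ tends to $0$ at infinity. The latter map is invariant under dilations up to changes of basis. So the dilates of $\Phi$, after these changes of basis, converge to it uniformly near $\ii$. By Proposition~\ref{prop:removable} they converge in $C^1$. Hence $\rho\|J_\rho(\ii\rho)\|\to2$. As $\|\bm_*\|=1$, Proposition~\ref{prop:order} bounds the orders of the poles at $0$ and $\infty$ by $3$.

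Finally, $G$ and $f$ are rational in the entries of $\Phi$, and $v^a$ is an affine function of $\Omega_{a0}$. Theorems~\ref{thm:rational} and \ref{thm:tau} and formula \eqref{eq:dim} complete the proof.
\end{proof}

\subsection{The moduli space}
Let $\mathcal M(\mathfrak R)$ be the set of parameters $(z_j,\mathbf c_j,h)$ for which a balanced solution with rod structure $\mathfrak R$ exists.

\begin{theorem}\label{thm:moduli}
The set $\mathcal M(\mathfrak R)$ is semialgebraic over $\mathbb Q$, and a description of it by polynomial equations and inequalities can be computed from $\mathfrak R$. In particular, it has finitely many connected components, and it is decidable whether it is empty.
\end{theorem}

\begin{proof}
By Theorems~\ref{thm:rational}, \ref{thm:tau} and \ref{thm:bh}, the entries of $\tau\Phi^{-1}$, the function $\tau$, and the function $e^{2\nu}$ lie in $\mathcal R$. Their degrees are bounded by a computable function of $n$ and $\ell$. So every solution is described by the parameters together with a fixed finite list of real coefficients.

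The requirements on these numbers are the following: $\tau$ has no zeros; $\Phi$ is real and positive with determinant one; $e^{2\nu}$ is positive; \eqref{eq:harm} and the equation for $\nu$ hold; and the conditions of Definition~\ref{def:bh} hold, including balance. Each is a first-order statement over the ordered field $\RR$ with rational coefficients. Indeed, the $r_j$ and the model maps are semialgebraic, and derivatives and limits are first-order notions. The relation $\asymp$ and the convergence in (iii) are expressed by matrix inequalities.

Conversely, any list of coefficients meeting these requirements defines a balanced solution, with $v^a$ obtained by integrating the closed form $K_{a0}$. Thus $\mathcal M(\mathfrak R)$ is defined by a first-order formula that can be written down from $\mathfrak R$. The Tarski--Seidenberg theorem gives an algorithm that eliminates the quantifiers, and a semialgebraic set has finitely many components \cite{BCR}.
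\end{proof}

This proves Theorem~\ref{main2}. The algorithm is not meant to be practical, and we do not decide here whether $\mathcal M(\mathfrak R)$ is empty for any particular $\mathfrak R$.

\end{document}
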